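\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\un}{\mathrm{un}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Class groups and Tate--Shafarevich groups of prime twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
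We prove that $\Q(\sqrt[3]{p})$ has even class number for infinitely many primes $p$ in any reduced residue class. We also construct elements of Tate--Shafarevich groups in Sylvester's families of rank $0$ curves. For each of
\[x^3+y^3=p,\qquad x^3+y^3=p^2,\qquad x^3+y^3=25p^2,\]
there are infinitely many primes $p$ for which $\Sha$ has an element of order $2$, $5$ and $7$ respectively. The same holds for $y^2=x^3+p^3x$ with the orders $3$ and $5$. None of these curves has a rational isogeny of the relevant degree.

The classes come from points on an auxiliary curve with the same mod $\ell$ Galois representation. The primes come from theorems of Heath-Brown--Moroz and Xiao.
\end{abstract}
\maketitle

\section{Introduction}

The heuristics of Cohen--Martinet \cite{CM} and Delaunay \cite{Del} suggest that class groups and Tate--Shafarevich groups are non-trivial for a positive proportion of the members of most natural families. In a family indexed by a single prime $p$, it is hard to show even that they are non-trivial infinitely often. Genus theory and descent by isogeny may give nothing, and the usual explicit constructions require $p$ to be a value of a sparse polynomial.

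The fields $\Q(\sqrt[3]{p})$ with $p\equiv 2\pmod 3$ are a classical example. Their class numbers are prime to $3$ \cite{Hon} and have been tabulated at length \cite{WS,CM}. As far as we know, it had not been proved that infinitely many of them are greater than $1$.

\begin{theorem}\label{thm:class}
Let $a,N\geq 1$ and let $r$ be prime to $N$. There are infinitely many primes $p\equiv r\pmod N$ for which $\Q(\sqrt[3]{ap})$ has even class number.
\end{theorem}

There is a parallel question for the elliptic curves
\[C_n\colon x^3+y^3=nz^3.\]
P\'epin and Sylvester proved by $3$-descent that $C_p(\Q)$ and $C_{p^2}(\Q)$ are trivial for odd primes $p\equiv 2,5\pmod 9$. That descent produces no element of $\Sha$, and leaves open whether $\Sha$ is non-trivial for infinitely many of these curves. We show that it is.

\begin{theorem}\label{thm:sha}
Let $r\in\{2,5\}$.
\begin{enumerate}
\item There are infinitely many primes $p\equiv r\pmod 9$ with $\Sha(C_p)[2]\neq0$, and infinitely many with $\Sha(C_{p^2})[2]\neq 0$.
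\item There are infinitely many primes $p\equiv r\pmod 9$ with $\Sha(C_{p^2})[5]\neq0$.
\item There are infinitely many primes $p\equiv 2\pmod 9$ with $\Sha(C_{25p^2})[7]\neq0$.
\end{enumerate}
\end{theorem}

In particular, infinitely many elliptic curves over $\Q$ with only two bad primes have an element of order $5$ in $\Sha$, and infinitely many with only three bad primes have an element of order $7$. The method also applies to quartic twists.

\begin{theorem}\label{thm:quartic}
Let $\ell\in\{3,5\}$. There are infinitely many primes $p\equiv 7\pmod{16}$ for which the Tate--Shafarevich group of $y^2=x^3+p^3x$ has an element of order $\ell$.
\end{theorem}

These results are unconditional, and do not assume that $\Sha$ is finite. The primes we construct form a set of density zero, so the expected statements about positive proportions remain open.

\subsection{Strict Selmer classes}

All three theorems follow from the non-vanishing of one kind of Selmer group.

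\begin{definition}
Let $M$ be a finite $\Gal_\Q$-module and $T$ a finite set of primes. The \emph{strict Selmer group} $\Sel_T(M)\subset H^1(\Q,M)$ consists of the classes that are unramified at every prime and trivial at every prime of $T$.
\end{definition}

For suitable $T$, the group $\Sel_T(E[\ell])$ lies in the $\ell$-Selmer group of an elliptic curve $E$. It depends only on the Galois module $E[\ell]$. We can therefore construct its elements from points on any curve $E'$ with $E'[\ell]\simeq E[\ell]$, even if $E(\Q)=0$. When $\ell=2$, the same elements give unramified quadratic extensions of the cubic field attached to $E[2]$.

\subsection{Methods}

Let $f$ be a binary cubic form of discriminant $D$. By Cayley's syzygy, a solution of $f(x,y)=kp$ gives a point on
\[E'\colon Y^2=X^3-432Dk^2p^2.\]
Heath-Brown and Moroz \cite{HBM}, extending \cite{HB}, supply infinitely many primes $p$ of this form, with congruence conditions on $x$ and $y$. If $(x:y)$ is $q$-adically close to a zero of $f$, the point is divisible by $\ell$ over $\Q_q$. A congruence at one further prime keeps it from being divisible by $\ell$ over $\Q$. This gives a non-zero strict Selmer class for $E'[\ell]$.

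We then choose $f$ so that $E'[\ell]$ is the module we want. For $\ell=2$ the module is unchanged by quadratic twisting, and there are many choices. For $\ell=5$ and $7$, sextic reciprocity gives a congruence between twists by $p^2$ and twists by $p^4$. The congruence fixes the quadratic resolvent of $f$ up to two possibilities, and we use forms of discriminant $-135$ and $-175$.

For Theorem \ref{thm:quartic}, the cubic form is replaced by a polynomial $g(x,y^2)$ with $g$ quadratic. Its prime values come from Xiao's extension \cite{Xia} of the Friedlander--Iwaniec theorem \cite{FI}.

\subsection{Connection to modular forms of weight one}

Combining Theorem \ref{thm:class} with the Hecke reciprocity law of Shnidman and Siad \cite{SS} gives non-dihedral forms of weight one whose level is a fixed multiple of a prime. For forms of prime level, see \cite{Ser,BG}.

\begin{corollary}\label{cor:oct}
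For infinitely many primes $p$, there is an octahedral newform of weight one and level $3p$.
\end{corollary}

\subsection{Previous work}

Shnidman and Siad \cite{SS} compute the average size of the $2$-torsion in the class group of $\Q(\sqrt[3]{n})$ over cubefree $n$. For prime $n$ they make precise conjectures. The average size of the $2$-Selmer group of $C_n$ is computed in \cite{ABS}. These averages give no information about prime $n$. The relation between Mordell curves and $2$-class groups of pure cubic fields is studied in \cite{EFO,Lem}. Kezuka and Li \cite{KL} use it to express $\Sha(C_{2p})[2]$ and $\Sha(C_{2p^2})[2]$ in terms of the class group of $\Q(\sqrt[3]p)$.

Cassels \cite{Cas} showed that $\Sha(C_n)[3]$ can be arbitrarily large, and Fisher \cite{Fis} did the same for $\Sha[5]$ and $\Sha[7]$ in other families. Both use rational isogenies and many bad primes.

The ingredients of our proof have the following sources. Constructing elements of $\Sha$ from points on a congruent curve is the visibility method of Cremona and Mazur \cite{CrM}. The congruences of \S\ref{sec:cong} are known \cite{CF}, and are related to the Brauer classes of odd order studied in \cite{IS,ATN}. Jha, Majumdar and Sury \cite{JMS} used prime values of cubic forms to find primes that are sums of two rational cubes. Specializing near a degenerate fibre to control the bad primes is a standard device in class group constructions; see for instance \cite{GL}.

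\subsection{Notation}
\begin{itemize}
\item The letters $p$, $q$ and $\ell$ denote primes, and $v_q$ is the $q$-adic valuation.
\item $E_b$ is the curve $y^2=x^3+b$. It depends only on $b$ modulo sixth powers and is $3$-isogenous to $E_{-27b}$. We have $C_n\simeq E_{-432n^2}$.
\item $A_a$ is the curve $y^2=x^3+ax$. It depends only on $a$ modulo fourth powers and is $2$-isogenous to $A_{-4a}$.
\item For the curves $E_b$ we put $w=6$, and for the curves $A_a$ we put $w=4$. In both cases $K=\Q(\mu_w)$ is the field of complex multiplication.
\item $H^1_\un(\Q_q,M)$ is the subgroup of unramified classes.
\end{itemize}

\section{Strict Selmer groups}\label{sec:selmer}

\subsection{Elliptic curves}

We consider two kinds of pairs $(E,\ell)$, each with a finite set of \emph{exceptional primes}.
\begin{enumerate}
\item[(I)] $E=E_b$ or $E=A_a$, and $\ell\nmid w$. The only exceptional prime is $\ell$.
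\item[(II)] $E=E_b$ with $b\in\Z$, and $\ell=2$. The exceptional primes are $2$, $3$, and the primes $q\mid b$ with $3\mid v_q(b)$.
\end{enumerate}

\begin{lemma}\label{lem:local}
In both cases $H^1(\R,E[\ell])=0$. If $q$ is not exceptional, then the image of the Kummer map $E(\Q_q)\to H^1(\Q_q,E[\ell])$ is $H^1_\un(\Q_q,E[\ell])$.
\end{lemma}

\begin{proof}
The first claim is clear for odd $\ell$. In case (II), the polynomial $x^3+b$ has one real root, so $E[2]$ is a free $\F_2[\Gal(\C/\R)]$-module.

Let $q$ be non-exceptional, so $q\neq\ell$. The second claim is standard if $E$ has good reduction at $q$. Otherwise we show that $E(\Q_q)[\ell]=0$. Local duality and the Euler characteristic formula then give $H^1(\Q_q,E[\ell])=0$, which suffices.

In case (II), bad reduction forces $q\mid b$, and hence $3\nmid v_q(b)$. Thus $x^3+b$ has no root in $\Q_q$.

In case (I), the inertia group at $q$ acts non-trivially on $T_\ell E$, with determinant $1$. Over $K$, inertia acts through $\mu_w$ \cite[Theorem 6]{ST}. The image of inertia over $\Q$ therefore has order dividing $2w$, which is prime to $\ell$. A non-trivial element of the image has eigenvalues $\zeta^{\pm1}$, with $\zeta\neq1$ a root of unity of order prime to $\ell$. It fixes no non-zero vector of $E[\ell]$.
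\end{proof}

\begin{corollary}\label{cor:strict}
Let $(E,\ell)$ be of type \textup{(I)} or \textup{(II)}, and let $T$ contain its exceptional primes.
\begin{enumerate}
\item If some $P\in E(\Q)\setminus\ell E(\Q)$ lies in $\ell E(\Q_q)$ for all $q\in T$, then $\Sel_T(E[\ell])\neq0$.
\item If $E(\Q)=\ell E(\Q)$, then $\Sel_T(E[\ell])$ injects into $\Sha(E)[\ell]$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), the Kummer class of $P$ is non-zero and is trivial at the primes of $T$. It is unramified elsewhere by Lemma \ref{lem:local}. The same lemma shows that $\Sel_T(E[\ell])$ lies in the $\ell$-Selmer group of $E$. Under the hypothesis of (2), that group is isomorphic to $\Sha(E)[\ell]$.
\end{proof}

\subsection{Cubic fields}

We use the Selmer description of unramified quadratic extensions, as in \cite[\S2]{SS}. For a cubic field $F$, let $M_F$ be the kernel of the norm $\mathrm{Res}_{F/\Q}\mu_2\to\mu_2$. Kummer theory gives
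\begin{equation}\label{eq:kummer}
H^1(\Q,M_F)\simeq\ker\left(F^\times/F^{\times2}\to\Q^\times/\Q^{\times2}\right),
\end{equation}
compatibly with extension of the base field. If $b$ is not a cube, then $E_b[2]\simeq M_F$ for $F=\Q(\sqrt[3]b)$.

\begin{lemma}\label{lem:class}
Let $F$ be a pure cubic field. If $\Sel_T(M_F)\neq 0$ for some $T$, then $F$ has even class number.
\end{lemma}

\begin{proof}
Let $t\in F^\times$ represent a non-zero class. For every prime $q$, it is a square in $F\otimes\Q_q^{\un}$, so $F(\sqrt t)/F$ is unramified above $q$. Since $t$ has positive norm, it is positive at the only real place of $F$. Thus $F(\sqrt t)/F$ is an everywhere unramified quadratic extension.
\end{proof}

\section{Congruences between twists}\label{sec:cong}

In this section $\ell=w+\epsilon$ with $\epsilon=\pm1$. So $\ell\in\{5,7\}$ for the curves $E_b$, and $\ell\in\{3,5\}$ for the curves $A_a$. Put $\ell^*=(-1)^{(\ell-1)/2}\ell$. We include a proof of the congruences from \cite{CF} in the form we need.

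Let $q\nmid 6\ell$ be a prime that splits in $K$. Write $q=\pi\bar\pi$, with $\pi\equiv2\pmod 3$ if $w=6$ and $\pi\equiv1\pmod{2+2i}$ if $w=4$. Let $\chi=(\cdot/\pi)_w$ be the power residue symbol.

\begin{lemma}\label{lem:recip}
We have $\pi\equiv\chi(\ell^*)^\epsilon\,\bar\pi\pmod\ell$.
\end{lemma}

\begin{proof}
If $\epsilon=-1$, then $\ell$ is inert in $K$, and
\[(\pi/\ell)_w\equiv\pi^{\ell-1}\equiv\bar\pi/\pi\pmod\ell.\]
If $\epsilon=1$, then $\ell=\lambda\bar\lambda$ splits. Modulo $\lambda$ we have $\pi\equiv(\pi/\lambda)_w$ and $\bar\pi\equiv(\bar\pi/\lambda)_w=(\pi/\bar\lambda)_w^{-1}$. Hence $\pi/\bar\pi\equiv(\pi/\ell)_w$ modulo $\lambda$, and by symmetry also modulo $\bar\lambda$.

It remains to see that $(\pi/\ell)_w=(\ell^*/\pi)_w$. For $w=4$ this is biquadratic reciprocity, since $\ell^*\equiv1\pmod4$. For $w=6$, the squares of the two sides agree by cubic reciprocity. Their cubes are the Legendre symbols $(q/\ell)$ and $(\ell^*/q)$, which also agree.
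\end{proof}

\begin{lemma}\label{lem:irred}
The $\Gal_\Q$-module $E[\ell]$ is irreducible for $E=E_b$ and for $E=A_a$.
\end{lemma}

\begin{proof}
Suppose that $L\subset E[\ell]$ is a stable line, and let $\zeta$ generate $\mu_w$. If $\zeta L=L$, then $L=E[\lambda]$ for a split prime $\lambda\mid\ell$. This is impossible, since complex conjugation exchanges $E[\lambda]$ and $E[\bar\lambda]$. So $E[\ell]=L\oplus\zeta L$. As $\Gal_K$ commutes with $\zeta$, it acts by scalars, and hence with square determinant. But the mod $\ell$ cyclotomic character is surjective on $\Gal_K$.
\end{proof}

\begin{proposition}\label{prop:cong}
There is an isomorphism of $\Gal_\Q$-modules
\begin{enumerate}
\item $E_b[5]\simeq E_{b'}[5]$ if $16bb'\in 5^{-1}\Q^{\times6}$;
\item $E_b[7]\simeq E_{b'}[7]$ if $16bb'\in -7\,\Q^{\times6}$;
\item $A_a[3]\simeq A_{a'}[3]$ if $aa'\in -3^{-1}\Q^{\times4}$;
\item $A_a[5]\simeq A_{a'}[5]$ if $aa'\in 5\,\Q^{\times4}$.
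\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:irred}, Chebotarev and Brauer--Nesbitt, it is enough to compare the traces $a_q$ modulo $\ell$ for large $q$. They vanish when $q$ is inert in $K$. When $q$ splits, \cite[Chapter 18, Theorems 4 and 5]{IR} give
\[a_q(E_b)=-\Tr_{K/\Q}\big(\chi(4b)^{-1}\pi\big),\qquad a_q(A_a)=\Tr_{K/\Q}\big(\chi(-a)^{-1}\pi\big).\]
Put $(c,c')=(4b,4b')$ or $(-a,-a')$. In each of the four cases, $\chi(cc')=\chi(\ell^*)^\epsilon$. By Lemma \ref{lem:recip},
\[\overline{\chi(c')^{-1}\pi}=\chi(c)^{-1}\chi(\ell^*)^\epsilon\,\bar\pi\equiv\chi(c)^{-1}\pi\pmod\ell.\]
Taking traces finishes the proof.
\end{proof}

\section{Binary cubic forms with prime values}\label{sec:forms}

Let $f=a_0x^3+a_1x^2y+a_2xy^2+a_3y^3\in\Z[x,y]$ be irreducible, of discriminant $D$. Its covariants
\[H=(a_1^2-3a_0a_2)x^2+(a_1a_2-9a_0a_3)xy+(a_2^2-3a_1a_3)y^2,\qquad G=f_xH_y-f_yH_x\]
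satisfy Cayley's syzygy $G^2=4H^3-27Df^2$. A vector $u=(x,y)$ with $f(u)\neq0$ therefore gives a point
\[P_u=(4H(u),4G(u))\quad\text{on}\quad\mathcal E_u:=E_{-432Df(u)^2}.\]
Throughout this section we fix a prime $\ell\neq3$.

\subsection{Over local fields}

Call $u\in\Q_q^2$ with $f(u)\neq 0$ \emph{divisible} if $P_u\in\ell\mathcal E_u(\Q_q)$. Call $f$ \emph{isotropic at $q$} if it has a zero in $\mathbb P^1(\Q_q)$.

\begin{lemma}\label{lem:forms}
Let $q$ be a prime and let $c\in\Q_q^\times$.
\begin{enumerate}
\item Divisibility is a locally constant property on $\{u\in\Q_q^2: f(u)\neq0\}$.
\item If $f$ is isotropic at $q$, there is a divisible $u$ with $f(u)=c$.
\item If $f$ is isotropic at $q$ and $E_{-432Dc^2}(\Q_q)$ is not $\ell$-divisible, there is a non-divisible $u$ with $f(u)=c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $E=E_{-432Dc^2}$. Let $Z$ be the smooth plane cubic $cz^3=f(x,y)$, and consider the morphism
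\[\varphi\colon Z\to E,\qquad (x:y:z)\mapsto(4H/z^2,\,4G/z^3).\]
If $f(u)=cz^3\neq0$, then $(\mathcal E_u,P_u)\simeq(E,\varphi(u:z))$. The subgroup $\ell E(\Q_q)$ is open and closed in $E(\Q_q)$.

For (1), fix $u_0$ and take $c=f(u_0)$. For $u$ near $u_0$ we can write $f(u)=cz^3$ with $z$ near $1$. The claim follows from the continuity of $\varphi$.

The form $H$ does not vanish at a zero of $f$. Indeed, by covariance we may take the zero to be $(1,0)$. Then $a_0=0$ and $H(1,0)=a_1^2$, which is non-zero because the zero is simple. So $4H/z^2$ has double poles at the three points of $Z$ with $z=0$, and no other poles. Thus $\varphi$ has degree $3$ and sends these points to the origin.

Suppose now that $f$ is isotropic at $q$, so that one of the three points, say $\xi$, is defined over $\Q_q$. Every other point of $Z(\Q_q)$ close enough to $\xi$ has the form $(u:1)$ and maps into $\ell E(\Q_q)$. This proves (2).

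With $\xi$ as the origin of $Z$, the map $\varphi$ is a $3$-isogeny over $\Q_q$, so $\varphi(Z(\Q_q))\supset3E(\Q_q)$. As $\ell\neq3$, the map $Z(\Q_q)\to E(\Q_q)/\ell E(\Q_q)$ is surjective. Under the hypothesis of (3), the points with non-zero image form a non-empty open set. This set contains a point with $z\neq0$.
\end{proof}

\subsection{Over $\Q$}

We use the following result \cite[Theorem 1]{HBM}.

\begin{theorem}[Heath-Brown--Moroz]\label{thm:HBM}
Let $f\in\Z[x,y]$ be an irreducible cubic form, let $\gamma\in\Z^2$, and let $d,m\geq1$. Suppose that the polynomial $\Phi(\mathbf x)=m^{-1}f(\gamma+d\mathbf x)$ has integer coefficients and that no prime divides all its values on $\Z^2$. Then $\Phi(\Z^2)$ contains infinitely many primes.
\end{theorem}

Fix $k,N\geq1$ and an integer $r$ prime to $N$. For each prime $q$, put
\[R_q=\{s\in\Z_q^\times: s\equiv r\bmod N\Z_q\}.\]
This is a non-empty open set, equal to $\Z_q^\times$ if $q\nmid N$.

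\begin{proposition}\label{prop:primes}
Let $T$ be a finite set of primes. Assume that
\begin{enumerate}
\item[(a)] $f$ is isotropic at every $q\in T$;
\item[(b)] for every $q\mid DkN$, either $f$ is isotropic at $q$ or $f(\Q_q^2)$ meets $kR_q$.
\end{enumerate}
Then there are infinitely many primes $p\equiv r\pmod N$ for which $E'=E_{-432Dk^2p^2}$ has a point in $E'(\Q)\setminus\ell E'(\Q)$ that lies in $\ell E'(\Q_q)$ for all $q\in T$.
\end{proposition}

\begin{proof}
We first check that $f(\Q_q^2)$ meets $kR_q$ for every prime $q$. If $f$ is isotropic at $q$, this follows from Lemma \ref{lem:forms}(2). If it is not, then by (b) we may assume $q\nmid DkN$. By Hensel's lemma $f$ has no zero in $\mathbb P^1(\F_q)$, so $f(1,0)\in\Z_q^\times=kR_q$.

Choose a prime $q_0\notin T$, not dividing $6\ell DkN$, that splits completely in the splitting field of $f$ and in the $\ell$-division field of $E_{-432Dk^2}$. The group $E_{-432Dk^2}(\Q_{q_0})$ has $\ell$-torsion and has a pro-$q_0$ subgroup of finite index, so it is not $\ell$-divisible. Let $S$ consist of $T$, $q_0$, and the primes dividing $2DkN$.

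By Lemma \ref{lem:forms}, for each $q\in S$ there is a non-empty compact open set $U_q\subset\Q_q^2$ such that
\begin{itemize}
\item $f(U_q)\subset kR_q$;
\item every $u\in U_q$ is divisible, if $q\in T$;
\item no $u\in U_q$ is divisible, if $q=q_0$.
\end{itemize}
Choose $M\geq 1$, with prime factors in $S$, such that $MU_q\subset\Z_q^2$ for all $q\in S$. Put $m=kM^3$. By the Chinese remainder theorem, there are $\gamma\in\Z^2$ and a positive multiple $d$ of $m$, with prime factors in $S$, such that
\[\gamma+d\Z_q^2\subset MU_q\qquad\text{for all }q\in S.\]

Let $\Phi(\mathbf x)=m^{-1}f(\gamma+d\mathbf x)$. For $q\in S$, its values on $\Z^2$ lie in $R_q\subset\Z_q^\times$. In particular its constant term is an integer. Its other coefficients are integers because $m\mid d$. If $q\notin S$, then $q\geq3$ and $f$ is non-zero modulo $q$, so $f$ does not vanish on all of $\mathbb P^1(\F_q)$. Since $q\nmid d$, some value of $\Phi$ is prime to $q$.

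By Theorem \ref{thm:HBM}, there are infinitely many primes $p=\Phi(\mathbf x)$. Each lies in $R_q$ for all $q\mid N$, so $p\equiv r\pmod N$. The vector $u=(\gamma+d\mathbf x)/M\in\Q^2$ satisfies $f(u)=kp$ and lies in $U_q$ for all $q\in S$. Thus $P_u\in E'(\Q)$ is divisible by $\ell$ over $\Q_q$ for $q\in T$. It is not divisible by $\ell$ over $\Q_{q_0}$, and hence not over $\Q$.
\end{proof}

\section{$2$-torsion for prime cubic twists}

\subsection{Class groups}

\begin{theorem}\label{thm:two}
Let $a,N\geq1$ and let $r$ be prime to $N$. There are infinitely many primes $p\equiv r\pmod N$ such that $\Sel_{\{2,3\}}(M_F)\neq0$ for $F=\Q(\sqrt[3]{ap})$.
\end{theorem}

\begin{proof}
Choose a positive multiple $B$ of $6aN$ that is not of the form $n^2(n+1)$ with $n\in\Z$. Then
\[f=x^3-x^2y+By^3\]
is irreducible, of discriminant $D=B(4-27B)$. Let $T$ be the set of primes dividing $D$. It contains the primes dividing $6aN$.

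The coefficient of $x^2$ in $H$ is $1$, so $f$ has no triple root modulo any prime. Modulo a prime $q\in T$ it therefore has a double root and a simple root, both defined over $\F_q$. By Hensel's lemma, $f$ is isotropic at $q$.

Take $k=2a|D|$. Every prime dividing $DkN$ lies in $T$, so Proposition \ref{prop:primes} applies with $\ell=2$. For the primes $p\notin T$ that it provides, we have $E'=E_b$ with
\[b=-432Dk^2p^2=(-12D)^3(ap)^2.\]
Hence $E'[2]\simeq M_F$. As $v_p(b)=2$, the exceptional primes of $(E',2)$ lie in $T$. By Corollary \ref{cor:strict}(1), the subgroup $\Sel_T(M_F)$ of $\Sel_{\{2,3\}}(M_F)$ is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Combine Theorem \ref{thm:two} and Lemma \ref{lem:class}.
\end{proof}

\subsection{Tate--Shafarevich groups}

We need the following cases of the classical descent; see \cite{Sel} or \cite[Chapter 15]{Mor}.

\begin{theorem}[P\'epin, Sylvester]\label{thm:sylvester}
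Let $p_1\equiv2\pmod9$ and $p_2\equiv5\pmod 9$ be odd primes. If $n$ is one of $p_1$, $p_2$, $p_1^2$, $p_2^2$ and $p_1^2p_2^2$, then $C_n(\Q)=0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:sha}\textup{(1)}]
Since $432=2\cdot6^3$, we have $C_n[2]\simeq M_F$ with $F=\Q(\sqrt[3]{2n^2})$. This field is $\Q(\sqrt[3]{4p})$ for $n=p$, and $\Q(\sqrt[3]{2p})$ for $n=p^2$. In both cases the exceptional primes of $(E_{-432n^2},2)$ are $2$ and $3$. Apply Theorem \ref{thm:two} with $N=9$, and with $a=4$ or $a=2$. The result follows from Theorem \ref{thm:sylvester} and Corollary \ref{cor:strict}(2).
\end{proof}

\section{$5$-torsion and $7$-torsion for prime cubic twists}

\subsection{The family $x^3+y^3=p^2$}

\begin{proof}[Proof of Theorem \ref{thm:sha}\textup{(2)}]
We apply Proposition \ref{prop:primes} with
\[f=x^3+3xy^2-y^3,\qquad D=-135,\qquad k=25,\qquad N=9,\qquad \ell=5,\qquad T=\{5\}.\]
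The polynomial $f(x,1)$ has no rational root. It has the simple root $4$ modulo $5$, so $f$ is isotropic at $5$. The only other prime dividing $DkN$ is $3$. In $\Z_3$ we have
\[f(1,-1)/k=1/5\equiv2\pmod9,\qquad f(0,1)/k=-1/25\equiv5\pmod 9.\]
So (a) and (b) hold for both $r=2$ and $r=5$.

The resulting curve is $E'=E_{2^43^65^5p^2}$. By Corollary \ref{cor:strict}(1), we have $\Sel_{\{5\}}(E'[5])\neq0$ for infinitely many $p\equiv r\pmod9$. The curve $C_{p^2}$ is $3$-isogenous to $E_{16p^4}$, and
\[16\cdot16p^4\cdot2^43^65^5p^2=5^{-1}(60p)^6.\]
Proposition \ref{prop:cong}(1) gives $C_{p^2}[5]\simeq E'[5]$. Since $C_{p^2}(\Q)=0$, Corollary \ref{cor:strict}(2) shows that $\Sha(C_{p^2})[5]\neq0$.
\end{proof}

\subsection{The family $x^3+y^3=25p^2$}

\begin{proof}[Proof of Theorem \ref{thm:sha}\textup{(3)}]
This time take $r=2$ and
\[f=x^3-x^2y+2xy^2-3y^3,\qquad D=-175,\qquad k=1,\qquad N=9,\qquad\ell=7,\qquad T=\{7\}.\]
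The polynomial $f(x,1)$ has no rational root. It has the simple root $0$ modulo $3$ and the simple root $3$ modulo $7$, so $f$ is isotropic at $3$ and $7$. At the prime $5$ we have $f(1,0)=1\in kR_5$. Thus Proposition \ref{prop:primes} applies, with $E'=E_{432\cdot175p^2}$.

By Corollary \ref{cor:strict}(1), we have $\Sel_{\{7\}}(E'[7])\neq0$ for infinitely many $p\equiv2\pmod9$. Now $C_{25p^2}\simeq E_{-432\cdot5^4p^4}$, and
\[16\cdot(-432\cdot5^4p^4)\cdot(432\cdot175p^2)=-7\,(60p)^6.\]
Proposition \ref{prop:cong}(2) gives $C_{25p^2}[7]\simeq E'[7]$. Theorem \ref{thm:sylvester}, with $p_1=p$ and $p_2=5$, gives $C_{25p^2}(\Q)=0$. We conclude by Corollary \ref{cor:strict}(2).
\end{proof}

\section{Prime quartic twists}

The primes now come from the following consequence of \cite[Theorem 1.1]{Xia}.

\begin{theorem}[Xiao]\label{thm:xiao}
Let $g\in\Z[x,y]$ be a primitive irreducible quadratic form, positive definite or indefinite, with $g(x,1)\not\equiv x(x+1)\pmod2$. Then there are infinitely many primes of the form $g(m,s^2)$ with $m,s\in\Z$.
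\end{theorem}

\begin{lemma}\label{lem:rank}
If $p\equiv7\pmod{16}$, then $A_{p^3}(\Q)$ is finite.
\end{lemma}

\begin{proof}
We use descent by $2$-isogeny \cite[\S X.4]{Sil}. Let $I,I'\subset\Q^\times/\Q^{\times2}$ be the images of $A_{p^3}(\Q)$ and $A_{-4p^3}(\Q)$ under the descent maps given by the $x$-coordinate. If $\varrho$ is the rank, then $2^{\varrho+2}=|I||I'|$. We have $I=\{1,p\}$, since $x\geq0$ on $A_{p^3}(\R)$. We also have $-p\in I'\subset\langle-1,2,p\rangle$.

If $|I'|>2$, then $I'$ contains some $e\in\{-1,-2,2\}$. The equation
\[W^2=eU^4-(4p^3/e)V^4\]
then has an integer solution with $\gcd(U,V)=1$. When non-zero, the first term on the right has even $p$-adic valuation and the second has odd valuation. So $e$ is a square modulo $p$, which forces $e=2$. Then $W$ is even, so $U$ and $V$ are odd, and
\[2(W/2)^2=U^4-p^3V^4\equiv10\pmod{16}.\]
This is impossible. Hence $\varrho=0$.
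\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quartic}]
For $m,s\in\Z$, define $x$, $y$, $p$, a curve $A'$, a point $P$ and a prime $q_0$ as follows.
\[
\begin{array}{c|c|c|c|c|c|c}
\ell & y & x & p & A' & P & q_0\\ \hline
3 & 9s & 44m+2y^2 & 27y^4-x^2 & A_{-27p} & (27y^2,\,27xy) & 11\\
5 & 25s & 38m+y^2 & 2x^2+5y^4 & A_{-20p} & (-10y^2,\,20xy) & 19
\end{array}
\]
Substitution shows that $P$ lies on $A'$.

In each row $p=g(m,s^2)$ for a quadratic form $g$. Its outer coefficients are $-2^411^2$ and $3^823$ for $\ell=3$, and $2^319^2$ and $5^87$ for $\ell=5$. Its middle coefficient is even. So $g$ is primitive and $g(m,1)$ is always odd. Up to squares its discriminant is $3$ or $-10$, and in the second case $g$ is positive definite. By Theorem \ref{thm:xiao}, we obtain infinitely many primes $p>19$. For these, $y$ is prime to $2q_0$, and it follows that $p\equiv7\pmod{16}$.

We check that $P\in\ell A'(\Q_\ell)$. The first coordinate of $P+(0,0)$ is $-p/y^2$ or $2p/y^2$, which has $\ell$-adic valuation at most $-4$. So $P+(0,0)$ lies in the subgroup
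\[\widehat{A'}(\ell^2\Z_\ell)=\ell\widehat{A'}(\ell\Z_\ell)\]
of the formal group. The point $(0,0)$ has order $2$, so it too is divisible by $\ell$.

Next we check that $P\notin\ell A'(\Q)$. Since $q_0\equiv3\pmod4$, the group $A'(\F_{q_0})$ has order $q_0+1=4\ell$. Its subgroup $\ell A'(\F_{q_0})$ is therefore killed by $4$. Reduce $P$ modulo $q_0$ and divide its coordinates by $y^2$ and $y^3$.
\begin{itemize}
\item For $\ell=3$ we get $(5,10)$ on $Y^2=X^3+6X$ over $\F_{11}$. Its double has $X=5$, so it has order $3$.
\item For $\ell=5$ we get $(9,1)$ on $Y^2=X^3+12X$ over $\F_{19}$. Its double has $X=17$, while the points of order $2$ have $X\in\{0,8,11\}$.
\end{itemize}
Neither point is killed by $4$, as required.

By Corollary \ref{cor:strict}(1), we have $\Sel_{\{\ell\}}(A'[\ell])\neq0$. Proposition \ref{prop:cong}(3) gives $A_{p^3}[3]\simeq A_{-27p}[3]$. Proposition \ref{prop:cong}(4), together with a $2$-isogeny, gives $A_{p^3}[5]\simeq A_{5p}[5]\simeq A_{-20p}[5]$. By Lemmas \ref{lem:rank} and \ref{lem:irred}, the group $A_{p^3}(\Q)$ is finite of order prime to $\ell$. Corollary \ref{cor:strict}(2) now gives $\Sha(A_{p^3})[\ell]\neq0$.
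\end{proof}

\section{Octahedral forms of level $3p$}

We use the following consequence of Hecke reciprocity, proved in \cite[\S3.2]{SS}: if $F$ is a pure cubic field, then the primes of $F$ above $3$ split in every unramified quadratic extension of $F$.

\begin{proposition}\label{prop:oct}
Suppose that $p\equiv1\pmod9$ and that $F=\Q(\sqrt[3]p)$ has even class number. Then there is an octahedral newform of weight one and level $3p$.
\end{proposition}

\begin{proof}
Let $F(\sqrt t)/F$ be an unramified quadratic extension. Then $(t)$ is the square of an ideal and $t$ has positive norm, so its norm is a square. By \eqref{eq:kummer}, $t$ defines a non-zero class in $H^1(\Q,M_F)$. A cocycle representing it gives a homomorphism
\[\bar\rho\colon\Gal_\Q\to M_F\rtimes S_3\simeq S_4\subset\mathrm{PGL}_2(\C).\]
Its image is $S_4$, because $M_F$ is irreducible and $H^1(S_3,M_F)=0$. It is unramified at all primes other than $3$ and $p$, and it is non-trivial on complex conjugation.

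The class of $t$ is trivial at $3$ by the result just quoted. It is trivial at $p$ because $H^1(\Q_p,M_F)=0$, as in the proof of Lemma \ref{lem:local}. So the restrictions of $\bar\rho$ at $3$ and $p$ cut out the same local fields as the normal closure of $F$. Since $p\equiv1\pmod9$, these are $\Q_3(\mu_3)$ and $\Q_p(\sqrt[3]p)$. Both are cyclic and tamely ramified.

At every prime, then, $\bar\rho$ has a local lift $\psi\oplus1$. The character $\psi$ has conductor exponent $1$ at $3$ and $p$, and is unramified elsewhere. By Tate's theorem \cite[\S6]{Ser}, there is a global lift $\rho\colon\Gal_\Q\to\mathrm{GL}_2(\C)$ that agrees with these local lifts on all inertia groups. It is odd and irreducible, of conductor $3p$. By the Langlands--Tunnell theorem \cite{Tun}, it comes from a newform of weight one and level $3p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:oct}]
Apply Theorem \ref{thm:class} with $a=r=1$ and $N=9$, and then Proposition \ref{prop:oct}.
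\end{proof}

\end{document}
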